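\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
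\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The local limit problem]{Restricted spectral gap and the local limit problem on simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a symmetric, finitely supported probability measure with algebraic entries which generates a dense subgroup of a non-compact simple Lie group $G$. We prove that Bougerol's local limit theorem holds for $\mu$ on the symmetric space of $G$, provided that the walk, conditioned to return to a compact set, escapes proper subgroups exponentially fast. The support of $\mu$ need not be close to the identity. For free subgroups of $\PSL_2(\R)$ the condition is also necessary. We then show that without such a condition the local limit problem has a negative answer: there is a symmetric walk with rational steps, dense in $\SL_{15}(\R)$, which does not even equidistribute locally.
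\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
In 1963, Arnold and Krylov proved that random products of rotations generating a dense group equidistribute on the sphere, and asked what happens in the Euclidean and hyperbolic planes \cite{AK63}. In a non-compact space the walk leaves every bounded set, so the question concerns its distribution conditioned on returning. The Euclidean case was solved by Kazhdan and Guivarc'h \cite{Ka65,Gu76}, and in all dimensions by Varj\'u \cite{Va15}. For nilpotent groups see \cite{Br05,BB23}.

We study the semisimple case. Throughout, $G$ is a connected non-compact simple Lie group with trivial center, and $X=G/K$ is its symmetric space. Let $\mu$ be a symmetric probability measure on $G$ whose support generates a dense subgroup $\Gamma$. Denote by $\lambda$ the left regular representation of $G$ and put $\rho=\|\lambda(\mu)\|$. Let $\ell$ be the real rank of $G$ plus twice the number of indivisible positive restricted roots.

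\begin{definition}
We say that $\mu$ satisfies the {\it local limit theorem} if there is a continuous function $\psi>0$ on $G$ such that
\begin{equation}\label{LLT}
\lim_{n\to\infty}\frac{n^{\ell/2}}{\rho^n}\int_G f(gx)\,d\mu^{*n}(g)=\int_G f(gx)\psi(g)\,dg
\qquad\text{for all $f\in C_c(X)$, $x\in X$.}
\end{equation}
\end{definition}

Bougerol proved \eqref{LLT} under a moment assumption when some power of $\mu$ is non-singular with respect to Haar measure \cite{Bo81}. The {\it local limit problem} asks whether it also holds for finitely supported measures; see the survey \cite{Br04} and the introduction of \cite{Ko22}.

The strongest result known to us is due to Kogler \cite{Ko22}. He reduced \eqref{LLT} to the quasicompactness of an operator on the Furstenberg boundary. He verified quasicompactness for measures which live in a sufficiently small neighborhood of the identity and satisfy a non-concentration estimate tied to the size of that neighborhood. His proof and his examples rest on the {\it restricted spectral gap} theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG15}, and have a precursor in work of Bourgain \cite{Bo12}. These examples are manufactured inside $\Gamma$ by a pigeonhole argument. The results do not say what happens for a measure given in advance.

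\subsection{Main results}
We call $\mu$ {\it algebraic} if it is symmetric and finitely supported, $\Gamma$ is dense, and $\Ad(\Gamma)$ has algebraic entries in some basis of the Lie algebra. We will compare $\rho$, which is the exponential rate of return to a compact set, with the rate of return inside a proper subgroup.

\begin{definition}
Let $Q$ range over compact subsets and $H$ over proper closed subgroups of $G$. Put
$$\rho_*=\sup_Q\;\limsup_{n\to\infty}\;\sup_H\;\mu^{*2n}(H\cap Q)^{1/2n}.$$
\end{definition}

Write $\rho_\Gamma=\lim_n\mu^{*2n}(\{1\})^{1/2n}$ for the spectral radius of the walk on the abstract group $\Gamma$. One always has $\rho_\Gamma\le\rho_*\le\rho$.

\begin{main}[local limit theorem]\label{A}
If $\mu$ is algebraic and $\rho_*<\rho$, then $\mu$ satisfies the local limit theorem.
\end{main}

Our second result shows that the hypothesis $\rho_*<\rho$ cannot be dropped, and answers the local limit problem in the negative. Note that $\PGL_{15}(\R)\cong\SL_{15}(\R)$.

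\begin{main}[failure of equidistribution]\label{B}
Let $G=\PGL_{15}(\R)$ and $\Omega=\{g\in G:\|g\|\,\|g^{-1}\|\le2\}$, where $\|\cdot\|$ is the operator norm. There exist a symmetric, finitely supported probability measure $\mu$ on $\PGL_{15}(\Q)$ generating a dense subgroup of $G$, and a sequence $n_k\to\infty$, such that
$$\mu^{*n_k}(\,\cdot\,\cap\Omega)\big/\mu^{*n_k}(\Omega)$$
converges in total variation to a purely atomic measure which charges the identity.

In particular, \eqref{LLT} fails for $\mu$, and it still fails if $n^{\ell/2}\rho^{-n}$ is replaced by any other normalization.
\end{main}

Theorem \ref{A} follows from a form of restricted spectral gap in which the gap is measured from $\rho$ rather than from $1$. Let $T=\rho^{-1}\lambda(\mu)$, and let $E_\eta$ be the spectral projection of $T$ for the set $\{x:|x|\ge1-\eta\}$.

\begin{main}[restricted spectral gap below the norm]\label{C}
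For an algebraic measure $\mu$, the following are equivalent:
\begin{enumerate}
\item $\rho_*<\rho$.
\item There is $\eta\in(0,1)$ such that the restriction of $E_\eta$ to $L^2(Q)$ is a compact operator, for every compact $Q\subset G$.
\end{enumerate}
\end{main}

Condition (2) implies that $\|\mu*F\|_2\le(1-\eta/2)\rho\|F\|_2$ for all $F\in L^2(Q)$ orthogonal to a finite dimensional subspace. This is the shape of the conclusion in \cite[Theorem B]{BISG15}.

In the hyperbolic plane the criterion takes a simple form.

\begin{mcor}\label{D}
Let $\mu$ be an algebraic measure on $G=\PSL_2(\R)$. If $\rho_\Gamma<\rho$, then $\mu$ satisfies the local limit theorem. If $\Gamma$ is word hyperbolic, for instance free, then the converse holds as well.
\end{mcor}

\begin{remark}\label{example}
The criterion can be checked by hand. For example, \eqref{LLT} holds for the uniform measure on the two matrices
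$$\begin{pmatrix}1&\sqrt2-1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\sqrt2-1&1\end{pmatrix}$$
and their inverses. See Section \ref{plane}.
\end{remark}

\begin{remark}
Three questions are left open. We do not know whether $\rho_\Gamma=\rho$ can occur in $\PSL_2(\R)$, so the hyperbolic plane is reduced to this inequality but not decided for every measure. Outside the setting of Corollary \ref{D}, we do not know whether \eqref{LLT} forces $\rho_*<\rho$. Finally, we cannot remove algebraicity from Theorem \ref{A}.
\end{remark}

\subsection{On the proofs}
Theorem \ref{C} follows the scheme of \cite{BISG15}, which adapts the method of Bourgain and Gamburd \cite{BG08} to non-compact groups: escape from subgroups, flattening, and a mixing inequality. Flattening needs measures with controlled support. In \cite{BISG15} this is why the generators are taken close to the identity.

We apply the scheme to the measures $\rho^{-n}\mu^{*n}$, restricted to a fixed compact set. A quadratic form on $L^2(Q)$ sees only such a restriction, so the support is bounded for free. The restricted measures are no longer convolution powers of a probability measure. We propagate their non-concentration from one scale to the next by using that $T$ is a contraction.

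For Theorem \ref{B} we use $\Gamma\cong\Z^5*\Z/2\Z$, where $\Z^5$ is diagonal and the involution has small weight. Cartwright \cite{Ca88} discovered that a walk on such a free product can inherit its behavior from the abelian factor. The new point is to show that few words come back to $\Omega$. We prove that roughly half of the information in such a word can be recovered by reading it from the left or from the right.

\subsection{Organization of the paper}
Section 2 collects the results that we quote and deduces Theorem \ref{A} from Theorem \ref{C}. Sections 3 and 4 prove Theorem \ref{C}, and Section 5 proves Corollary \ref{D}. Section 6 proves Theorem \ref{B} and can be read independently.

\section{Preliminaries}

\subsection{Terminology}
Let $d=\dim G$. We identify $G$ with $\Ad(G)\subset\GL_d(\R)$ and measure distances in the Hilbert--Schmidt norm. We write $B_s$ for the closed ball of radius $s$ around $1$, $A^{(s)}$ for the closed $s$-neighborhood of $A\subset G$, and $|A|$ for its Haar measure. Put $P_s=\one_{B_s}/|B_s|$.

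Translating by an element of $B_r$, on either side, moves the points of $B_s$ by $O(r)$. Hence, for small $s$ and $r\le s$,
\begin{equation}\label{approx}
\|P_r*P_s-P_s\|_1+\|P_s*P_r-P_s\|_1\le Cr/s.
\end{equation}

Put $\nu_n=\rho^{-n}\mu^{*n}$, so that $T^n=\lambda(\nu_n)$ is a self-adjoint contraction. Since $\delta_x*\one_Y=\one_{xY}$, all compact sets $D,Y\subset G$ satisfy
\begin{equation}\label{basic}
\nu_n(D)\,|Y|\le\langle T^n\one_Y,\one_{DY}\rangle
\qquad\text{and}\qquad
\|T^k\one_Y\|_2^2\le\nu_{2k}(YY^{-1})\,|Y|.
\end{equation}
In particular $\sup_n\nu_n(D)<\infty$, which shows that $\rho_*\le\rho$.

\subsection{Quoted results}
The first three statements are Proposition 3.9, Lemma 4.1 and Theorem 5.1 of \cite{BISG15}. The second builds on \cite{dS15,BdS16}.

\begin{proposition}[Diophantine property]\label{dioph}
Let $\mu$ be algebraic. There is $C_1>0$ such that, for every $n\ge1$ and every non-discrete proper closed subgroup $H<G$, the set $\operatorname{supp}(\mu^{*n})\cap H^{(e^{-C_1n})}$ lies in a proper closed subgroup of $G$.
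\end{proposition}

\begin{lemma}[flattening]\label{flat}
For all $\alpha,\kappa>0$ there are $\beta,\gamma>0$ with the following property for all small $\delta>0$. Let $\sigma$ be a symmetric probability measure on $B_{\delta^{-\beta}}$. Suppose that $\|\sigma*P_\delta\|_2\ge\delta^{-\alpha}$, and that $(\sigma*\sigma)(H^{(s)})\le\delta^{-\gamma}s^\kappa$ for all $s\ge\delta$ and all proper closed connected subgroups $H$. Then $\|\sigma*\sigma*P_\delta\|_2\le\delta^\gamma\|\sigma*P_\delta\|_2$.
\end{lemma}

\begin{theorem}[mixing inequality]\label{mix}
For every compact $Q\subset G$ there are $a,b,\kappa'>0$ such that
$$\|f*F\|_2^{16d}\le a\|P_s*F\|_2+bs^{\kappa'}$$
for all unit vectors $f\in L^2(G)$ and $F\in L^2(Q)$, and all $0<s<1$.
\end{theorem}

Let $S<G$ be a minimal parabolic subgroup, and let $\pi$ be the quasi-regular representation of $G$ on $L^2(G/S)$.

\begin{theorem}[Kogler \cite{Ko22}]\label{kogler}
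Let $\mu$ be symmetric and finitely supported, and suppose that $\Gamma$ is dense. If the essential spectral radius of $\pi(\mu)$ is smaller than its spectral radius, then \eqref{LLT} holds.
\end{theorem}

We also use the Zassenhaus lemma \cite[Theorem 8.16]{Ra72}: there is a neighborhood $U$ of $1$ such that $\Sigma\cap U$ generates a nilpotent group, for every discrete subgroup $\Sigma<G$.

\subsection{Deduction of Theorem \ref{A} from Theorem \ref{C}}\label{deduction}
Choose a Borel section of $G\to G/S$ with values in $K$. Induction in stages identifies $L^2(G)$ with $L^2(G/S;L^2(S))$ in such a way that
$$(\lambda(g)\Phi)(x)=J_g(x)^{1/2}\,\lambda_S(c(g,x))\,\Phi(g^{-1}x),\qquad
(\pi(g)F)(x)=J_g(x)^{1/2}F(g^{-1}x).$$
Here $J_g$ is the Radon--Nikodym derivative, and $c(g,\cdot)$ takes values in a compact subset of $S$. Replacing $\Phi$ by its pointwise norm shows that $\rho\le\|\pi(\mu)\|$.

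Since $S$ is amenable, for every $\varepsilon>0$ there is a unit vector $\chi\in C_c(S)$ such that
\begin{equation}\label{lift}
\|T(F\otimes\chi)-\rho^{-1}(\pi(\mu)F)\otimes\chi\|_2\le\varepsilon\|F\|_2
\qquad\text{for all $F\in L^2(G/S)$.}
\end{equation}
Thus $\|\pi(\mu)\|=\rho$, as is well known.

Let $\eta$ be given by Theorem \ref{C}, and take $\varepsilon=\eta/8$. Suppose that the essential spectrum of $\rho^{-1}\pi(\mu)$ contains a point $\theta$ with $|\theta|\ge1-\eta/2$. By Weyl's criterion, there are unit vectors $F_n\to0$ weakly with $\|\rho^{-1}\pi(\mu)F_n-\theta F_n\|_2\to0$.

The unit vectors $\Phi_n=F_n\otimes\chi$ tend weakly to $0$ and are supported in the compact set $K\operatorname{supp}(\chi)$. Hence $\|E_\eta\Phi_n\|_2\to0$. On the other hand, \eqref{lift} gives
$$\|(1-E_\eta)\Phi_n\|_2\le\frac2\eta\,\|(T-\theta)\Phi_n\|_2\le\frac14+o(1).$$
This is a contradiction, so Theorem \ref{kogler} applies. \hfill$\blacksquare$

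\section{Escape from subgroups}

For a closed subgroup $H<G$ and $0<s\le1$, put $Y_{H,s}=(H\cap B_1)B_s$. These sets will serve as test sets in \eqref{basic}.

\begin{lemma}\label{tube}
For every compact $Q\subset G$ there is $C_Q>0$ such that
$$|(H^{(s)}\cap Q)\,Y_{H,s}|\le C_Q|Y_{H,s}|\qquad\text{for all $H$ and $0<s\le1$.}$$
\end{lemma}

{\it Proof.} Multiplication and inversion are Lipschitz on compact sets. So the set on the left is contained in $(H\cap Q')B_{C's}$, where the compact set $Q'$ and the constant $C'$ depend only on $Q$.

Choose a maximal subset of $H\cap Q'$ whose distinct elements $h,h'$ satisfy $h^{-1}h'\notin B_1\cap B_1^{-1}$. Its size is bounded in terms of $Q'$. Thus $H\cap Q'$ is covered by boundedly many left translates of $H\cap B_1$. Likewise, $B_{C's}$ is covered by boundedly many right translates of $B_s$. The lemma follows because $G$ is unimodular. \hfill$\blacksquare$

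\begin{proposition}\label{escape}
Let $\mu$ be algebraic with $\rho_*<\rho$. There are $\kappa,A>0$ with the following property. For every compact $Q\subset G$ there is $C>0$ such that
$$\nu_n(H^{(s)}\cap Q)\le Cs^\kappa$$
for all $0<s<1$, all $n\ge A\log(1/s)$, and all proper closed connected subgroups $H<G$.
\end{proposition}

It will matter that $\kappa$ and $A$ do not depend on $Q$.

{\it Proof.} Since $\sup_n\nu_n(Q)<\infty$, we may assume that $s$ is small. If $H$ is trivial we replace it by $K$, so we may also assume that $H$ is not discrete.

Write $Y=Y_{H,s}$. There are a compact set $Q_0$ and a constant $C_0\ge1$, depending only on $G$, such that $YY^{-1}\subset H^{(C_0s)}\cap Q_0$. Choose $c>0$ with $\rho_*<e^{-c}\rho$, and let
$$k=\Big\lfloor\frac{1}{2C_1}\log\frac1{C_0s}\Big\rfloor .$$
By Proposition \ref{dioph}, the set $\operatorname{supp}(\mu^{*2k})\cap H^{(C_0s)}$ lies in a proper closed subgroup. The definition of $\rho_*$ therefore gives
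$$\nu_{2k}(YY^{-1})\le Ce^{-2ck}\le C's^{c/C_1}.$$

Now let $D=H^{(s)}\cap Q$ and $n\ge k$. Since $T$ is a contraction, \eqref{basic} and Lemma \ref{tube} imply that
$$\nu_n(D)\,|Y|\le\|T^k\one_Y\|_2\,|DY|^{1/2}\le C_Q^{1/2}\,\nu_{2k}(YY^{-1})^{1/2}\,|Y|.$$
So we can take $\kappa=c/(2C_1)$ and $A=1/(2C_1)$. \hfill$\blacksquare$

\section{Proof of Theorem \ref{C}}

\subsection{An estimate at one scale}
For $j\ge1$, put $\Delta_j=P_{2^{-j-1}}-P_{2^{-j}}$.

\begin{proposition}\label{scale}
Let $\mu$ be algebraic with $\rho_*<\rho$. There are an integer $A'\ge1$ and constants $c,C>0$ such that, for all large $j$ and all unit vectors $F\in L^2(B_1)$,
$$\|T^{A'j}(\Delta_j*F)\|_2\le C2^{-cj}.$$
\end{proposition}

{\it Proof.} Put $r=2^{-j}$, $\delta=r^2$ and $F_j=\Delta_j*F$. Then $F_j$ is supported in $B_1B_1$ and $\|F_j\|_2\le2$. By \eqref{approx},
\begin{equation}\label{freq}
\|P_\delta*F_j-F_j\|_2\le Cr\qquad\text{and}\qquad\|P_{\sqrt r}*F_j\|_2\le C\sqrt r.
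\end{equation}
Apply Theorem \ref{mix} with $s=\sqrt r$. By homogeneity, there is $\theta\in(0,1)$, depending only on $G$, such that
\begin{equation}\label{mixj}
\|f*F_j\|_2\le Cr^\theta\|f\|_2\qquad\text{for all $f\in L^2(G)$.}
\end{equation}

Let $\kappa,A$ be as in Proposition \ref{escape}, and put $\alpha=\theta/4$. Let $\beta,\gamma$ be given by Lemma \ref{flat} for $\alpha$ and $\kappa$. Put $k_0=\lceil d/\gamma\rceil$ and $L=2^{k_0}$. Choose an integer $A'\ge2A$ and let $n=A'j$, so that $n\ge A\log(1/\delta)$.

Let $Q=(B_1B_1)(B_1B_1)^{-1}$, and let $\sigma$ be the restriction of $\nu_{2n}$ to $Q$. This measure is symmetric, and its mass $M$ is bounded independently of $j$. Since $\langle\lambda(g)F_j,F_j\rangle=0$ for $g\notin Q$, we have
\begin{equation}\label{quad}
\|T^nF_j\|_2^2=\langle\sigma*F_j,F_j\rangle\le2\|\sigma*F_j\|_2.
\end{equation}
If $M\le\delta^{\gamma/(4L)}$, the result follows from \eqref{quad}. So assume that $M>\delta^{\gamma/(4L)}$, and put $\bar\sigma=\sigma/M$.

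{\bf Claim.} For large $j$ we have $\|\bar\sigma^{*L}*P_\delta\|_2\le\delta^{-\alpha}$.

{\it Proof of the claim.} Let $0\le i<k_0$. The measure $\bar\sigma^{*2^{i+1}}$ is supported in the fixed compact set $Q^L$, and it is dominated by $\delta^{-\gamma/4}\nu_{2^{i+2}n}$. By Proposition \ref{escape},
$$\bar\sigma^{*2^{i+1}}(H^{(s)})\le C\delta^{-\gamma/4}s^\kappa\le\delta^{-\gamma}s^\kappa$$
for $\delta\le s<1$ and every proper closed connected $H$. For $s\ge1$ the final bound is trivial. Also $Q^L\subset B_{\delta^{-\beta}}$ when $j$ is large.

The norms $\|\bar\sigma^{*2^i}*P_\delta\|_2$ do not increase with $i$. If the claim failed, Lemma \ref{flat} would therefore apply to $\bar\sigma^{*2^i}$ for every $i<k_0$. This would give $\|\bar\sigma^{*L}*P_\delta\|_2\le\delta^{\gamma k_0}\|P_\delta\|_2\le1$, a contradiction. \hfill$\square$

Combining the claim with \eqref{freq} and \eqref{mixj}, we get
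$$\|\bar\sigma^{*L}*F_j\|_2\le\|(\bar\sigma^{*L}*P_\delta)*F_j\|_2+Cr\le Cr^{\theta/2}.$$
Since $\lambda(\bar\sigma)$ is self-adjoint, the spectral theorem and H\"older's inequality give
$$\|\bar\sigma*F_j\|_2\le\|F_j\|_2^{1-1/L}\,\|\bar\sigma^{*L}*F_j\|_2^{1/L}\le Cr^{\theta/(2L)}.$$
As $M$ is bounded, \eqref{quad} completes the proof. \hfill$\blacksquare$

\subsection{End of the proof}

{\bf (1) $\Longrightarrow$ (2).} Choose $\eta\in(0,1)$ with $(1-\eta)^{-A'}<2^c$. We have $\|E_\eta\xi\|_2\le(1-\eta)^{-n}\|T^n\xi\|_2$ for all $\xi$ and $n$. By Proposition \ref{scale}, the operators $E_\eta\lambda(\Delta_j):L^2(B_1)\to L^2(G)$ have summable norms.

Convolution by a function in $L^2(G)$ is a Hilbert--Schmidt operator from $L^2(B_1)$ to $L^2(G)$. Moreover, $\lambda(P_{1/2})+\sum_{j\ge1}\lambda(\Delta_j)$ converges strongly to the identity. Hence the restriction of $E_\eta$ to $L^2(B_1)$ is a norm limit of compact operators.

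Finally, $E_\eta$ commutes with right translations, and every compact set is covered by finitely many right translates of $B_1$. \hfill$\square$

{\bf (2) $\Longrightarrow$ (1).} Let $H$ be a proper closed subgroup, and put $Y=Y_{H,s}$. By \eqref{basic} and Lemma \ref{tube},
$$\nu_n(H\cap Q)\le C_Q^{1/2}\Big((1-\eta)^n+|Y|^{-1/2}\|E_\eta\one_Y\|_2\Big).$$
As $s\to0$ we have $|Y|\to|H\cap B_1|=0$. So the unit vectors $|Y|^{-1/2}\one_Y\in L^2(B_1B_1)$ tend weakly to $0$, and the last term tends to $0$ by compactness. Since $C_Q$ does not depend on $H$, we obtain $\rho_*\le(1-\eta)\rho$. \hfill$\blacksquare$

\section{Proof of Corollary \ref{D}}\label{plane}

We first show that $\rho_*=\rho_\Gamma$ when $G=\PSL_2(\R)$. Let $H<G$ be a proper closed subgroup. If $H$ is not discrete, it normalizes a proper non-zero subalgebra, and so is virtually solvable. If $H$ is discrete, then $H\cap U$ generates a nilpotent group, where $U$ is a Zassenhaus neighborhood.

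In both cases, $H\cap Q$ is covered by left cosets of a virtually solvable group $\Sigma$, and the number of cosets is bounded in terms of $Q$. Since $\Gamma\cap\Sigma$ is amenable, $\mu$ acts on $\ell^2(\Gamma/(\Gamma\cap\Sigma))$ with norm at most $\rho_\Gamma$. Thus each coset has $\mu^{*n}$-measure at most $\rho_\Gamma^n$. This proves that $\rho_*=\rho_\Gamma$, and the first assertion follows from Theorem \ref{A}.

Conversely, assume \eqref{LLT}. Here $\ell=3$. The limit measure on $X$ has no atoms, so $n^{3/2}\rho^{-n}\mu^{*n}(\{1\})\to0$. If $\Gamma$ is word hyperbolic, then it is non-elementary, being dense in $G$. Gou\"ezel's theorem \cite{Go14} then gives $\mu^{*2n}(\{1\})\asymp\rho_\Gamma^{2n}n^{-3/2}$. Hence $\rho_\Gamma<\rho$. \hfill$\blacksquare$

Let us verify Remark \ref{example}. Put $x=\sqrt2-1$. The two matrices generate a free group by ping-pong, since the Galois conjugate of $x$ has modulus greater than $2$. So $\rho_\Gamma=\sqrt3/2$ by \cite{Ke59}. The group is Zariski dense, and it is not discrete by Shimizu's lemma, since $x^2<1$. Hence it is dense. For each generator $g$, averaging over unit vectors $v\in\R^2$ and using Jensen's inequality gives
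$$\langle\pi(g)\one,\one\rangle=\int\|g^{-1}v\|^{-1}dv\ge\Big(\int\|g^{-1}v\|^2dv\Big)^{-1/2}=\Big(1+\frac{x^2}2\Big)^{-1/2}>\frac{\sqrt3}2.$$
Since $\rho=\|\pi(\mu)\|$, we conclude that $\rho>\rho_\Gamma$.

\section{Proof of Theorem \ref{B}}

In this section $N=15$ and $G=\PGL_N(\R)$. For $1\le l\le N$, put $v_l=(l,l^2,l^3,l^4,l^5)\in\Z^5$. Any six of these vectors are affinely independent. The differences $v_l-v_{l'}$ with $l\ne l'$ are pairwise distinct. For a prime $p$ and $n\in\Z^5$, let
$$a(n)=\diag\big(p^{\langle n,v_1\rangle},\dots,p^{\langle n,v_N\rangle}\big).$$
Given an involution $t$, a {\it block} is a product $t\,a(n_1)\,t\cdots a(n_{k-1})\,t$ with $k\ge1$ and all $n_i\ne0$.

\subsection{The generators}
We use $p$-adic ping-pong, in the tradition of Tits \cite{Ti72}.

\begin{lemma}\label{gens}
There are a prime $p$ and $t\in\GL_N(\Q)$ with $t^2=1$ such that:
\begin{enumerate}
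\item all minors of size at most $5$ of every block are non-zero;
\item the group $\Gamma<G$ generated by $a(\Z^5)$ and $t$ is the free product $\Z^5*\Z/2\Z$, and it is dense in $G$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $q\le5$, let $h\in\GL_N$, and let $I$ be a $q$-element subset of $\{1,\dots,N\}$. Denote by $\xi_I(h)$ the minor of $h$ on the rows $I$ and the first $q$ columns. Denote by $\xi'_I(h)$ the minor of $h^{-1}$ on the last $q$ rows and the columns $I$. Call a non-empty family $\cI$ of $q$-element sets {\it small} if its union has at most $9$ elements.

For a small family, the regular function $\sum_{I\in\cI}\xi_I\xi'_I$ is not identically zero. Indeed, pick $I\in\cI$ and an injection $i\mapsto i'$ from $I$ into the complement of the union. Let the first $q$ columns of $h$ be the vectors $e_i+e_{i'}$, let the last $q$ be the vectors $-e_{i'}$, and fill in with the unused basis vectors. The last $q$ rows of $h^{-1}$ are then $e_i^*-e_{i'}^*$. Only $I$ contributes to the sum, and it contributes $\pm1$.

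Choose $h\in\GL_N(\Q)$ at which none of these finitely many functions vanishes. Then choose $p$ such that $h\in\GL_N(\Z_p)$ and all their values at $h$ are $p$-adic units. Taking singleton families, we see that every $\xi_I(h)$ and $\xi'_I(h)$ is a unit.

For a non-zero matrix $x$ over $\Q_p$, define $\overline x$ as follows: multiply $x$ by the power of $p$ that makes its largest entry a unit, and reduce modulo $p$. The map $x\mapsto\overline x$ is locally constant, and $\overline{xy}=\overline x\,\overline y$ whenever the right side is non-zero.

Let $J$ be the antidiagonal permutation matrix and $D=\diag(p,p^2,\dots,p^N)$. The matrix $\wedge^q(DJD^{-1})$ has a unique $p$-adically largest entry, indexed by the first $q$ rows and the last $q$ columns. So if $g$ is $p$-adically close to $hD$, then $t=gJg^{-1}$ satisfies
$$\overline{\wedge^qt}=\pm\big(\xi_I(h)\,\xi'_{I'}(h)\big)_{I,I'}\pmod p .$$
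This matrix has rank one and no zero entry. By weak approximation, we can take $g$ rational and also arbitrarily close to $1$ over $\R$.

For $n\ne0$, the matrix $\overline{\wedge^qa(n)}$ is the coordinate projection onto the family $\cI$ of sets $I$ that minimize $\sum_{l\in I}\langle n,v_l\rangle$. The function $l\mapsto\langle n,v_l\rangle$ takes each value at most five times. So the union of $\cI$ has at most $(q-1)+5\le9$ elements, and $\sum_{I\in\cI}\xi_I(h)\xi'_I(h)$ is a unit. By induction, $\overline{\wedge^qu}$ is a non-zero multiple of $\overline{\wedge^qt}$ for every block $u$. This proves (1).

A reduced word involving $t$ has no zero entry by (1), and $a(n)$ is not scalar for $n\ne0$. Hence $\Gamma$ is the free product.

The commutators $[t\,a(e_i)\,t,\;a(e_i)]$, $i=1,2$, generate a free group of rank two. If $g$ is close enough to $1$ over $\R$, then $t\,a(e_i)\,t$ is almost diagonal, so both commutators lie in a Zassenhaus neighborhood. Thus $\Gamma$ is not discrete.

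Finally, let $\mathbf H$ be the identity component of the Zariski closure of $\Gamma$. The Zariski closure of $a(\Z^5)$ is a torus, and it acts on the off-diagonal matrix units $E_{ll'}$ by distinct non-trivial characters. So the Lie algebra of $\mathbf H$ is spanned by diagonal matrices and some of the $E_{ll'}$. Being closed under brackets, these $E_{ll'}$ and all diagonal matrices span an associative algebra, which contains $\mathbf H$. But $t\,a(e_1)\,t\in\mathbf H$ has no zero entry, so every $E_{ll'}$ occurs. Hence $\Gamma$ is Zariski dense. The Lie algebra of its closure in $G$ is then a non-zero ideal, and so $\Gamma$ is dense. \hfill$\blacksquare$

\subsection{Counting the words that return}
Fix $p$ and $t$. From now on, $C$ denotes constants that depend only on $p$ and $t$. Every $w\in\Gamma$ has a unique expression
$$w=a(n_0)\,t\,a(n_1)\,t\cdots t\,a(n_m),\qquad n_1,\dots,n_{m-1}\ne0.$$
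Put $R_j=1+|n_j|$ and $\Pi(w)=(R_0\cdots R_m)/\max_jR_j$. Let $\cW_m$ be the set of $w\in\Gamma\cap\Omega$ that contain $m$ letters $t$.

\begin{proposition}\label{count}
For every $m\ge0$ we have $\sum_{w\in\cW_m}\Pi(w)^{-3}\le C^{m+1}$.
\end{proposition}

{\it Proof.} For an invertible matrix $g$, define
$$\omega(g)=1+\log\frac{\text{largest norm of a column of $g$}}{\text{sixth largest norm of a column of $g$}}.$$
For $w\in\cW_m$, let $g_j^-$ be the part of $w$ that precedes $a(n_j)$, and let $g_j^+=g_j^-a(n_j)$. Put
$$x_j=\min\{R_j,\omega(g_j^+)\}\qquad\text{and}\qquad y_j=\min\{R_j,\omega(g_j^-)\}.$$

{\bf Claim 1.} There is $C_2\ge1$ such that $\min\{x_i,y_j\}\le C_2(1+\sum_{i<l<j}R_l)$ for all $i<j$, and such that, for all $j$,
$$y_j\le C_2\Big(1+\sum_{l<j}R_l\Big)\qquad\text{and}\qquad x_j\le C_2\Big(1+\sum_{l>j}R_l\Big).$$

{\it Proof of Claim 1.} The last two bounds follow from $\omega(g)\le1+\log(\|g\|\,\|g^{-1}\|)$. For $x_j$ we also use that $w\in\Omega$.

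For the first bound, write $g_j^-=gu$, where $g=g_i^+$ and $u$ is a block. Put $L=1+\sum_{i<l<j}R_l$. The norm of $u$ and a common denominator of its entries are at most $e^{CL}$. By Lemma \ref{gens}, every $5\times5$ submatrix of $u$ therefore has an inverse of norm at most $e^{CL}$.

Rescale $g$ so that its largest column has norm $1$. Suppose that $\omega(g)$ and $\omega(gu)$ are both at least $1+\Lambda$. Let $I$ index the five largest columns of $g$, and let $I'$ index the five smallest columns of $gu$. The columns of $g$ outside $I$ have norm at most $e^{-\Lambda}$. The columns of $gu$ in $I'$ have norm at most $e^{CL-\Lambda}$. From
$$g_{\bullet,I}=\big((gu)_{\bullet,I'}-g_{\bullet,I^c}\,u_{I^c,I'}\big)\,(u_{I,I'})^{-1}$$
we get $1\le\|g_{\bullet,I}\|\le e^{CL-\Lambda}$. Hence $\Lambda\le CL$. \hfill$\square$

{\bf Claim 2.} We have $\prod_jx_jy_j\le C^{m+1}\Pi(w)^{11/10}$.

{\it Proof of Claim 2.} Fix $r\ge1$. Call $j$ {\it long} if $R_j>r$, and let $s(r)$ be the number of long indices. They cut the remaining indices into $s(r)+1$ gaps, some of which may be empty. Call a gap {\it wide} if it has more than $r^{1/10}$ elements. There are at most $(m+1)r^{-1/10}$ wide gaps.

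Put $r'=2C_2r^{11/10}$. If $x_j>r'$ or $y_j>r'$, then $j$ is long. For long $j$, attach $x_j$ to the gap after $j$ and $y_j$ to the gap before $j$. By Claim 1, an inner gap that is not wide carries at most one number greater than $r'$. An outer gap that is not wide carries none. A wide gap carries at most one more. Therefore
$$\#\{j:x_j>r'\}+\#\{j:y_j>r'\}\le\max\{s(r)-1,0\}+(m+1)r^{-1/10}.$$
Integrating against $dr/r$ over $[1,\infty)$, we obtain
$$\frac{10}{11}\sum_j\Big(\log^+\frac{x_j}{2C_2}+\log^+\frac{y_j}{2C_2}\Big)\le\log\Pi(w)+10(m+1).$$
This proves the claim. \hfill$\square$

{\bf Claim 3.} Let $b_0,\dots,b_m\ge1$. The number of $w\in\cW_m$ with $x_j\le b_j$ for all $j$ is at most $C^{m+1}\prod_jb_j^5$. The same holds with $y_j$ in place of $x_j$.

{\it Proof of Claim 3.} For any invertible $g$ and any $b\ge1$, at most $Cb^5$ vectors $n\in\Z^5$ satisfy $\omega(g\,a(n))\le b$. Indeed, for such an $n$ there are six indices $l$ for which the numbers
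$$\log\|ge_l\|+\langle n,v_l\rangle\log p$$
lie within $b$ of each other. The six vectors $v_l$ are affinely independent, so this confines $n$ to a ball of radius $Cb$. There are also at most $Cb^5$ vectors with $1+|n|\le b$.

Thus, once $n_0,\dots,n_{j-1}$ are known, the condition $x_j\le b_j$ leaves at most $Cb_j^5$ choices for $n_j$.

For the $y_j$ we read from the right. Let $u_j$ be the part of $w$ that follows $a(n_j)$. Then $g_j^-=w\,u_j^{-1}a(-n_j)$. Since $w\in\Omega$, we have $\omega(u_j^{-1}a(-n_j))\le\omega(g_j^-)+\log2$. So, once $n_{j+1},\dots,n_m$ are known, the condition $y_j\le b_j$ leaves at most $Cb_j^5$ choices for $n_j$. \hfill$\square$

We now sort $\cW_m$ into classes according to the integers $k_j=\lfloor\log_2R_j\rfloor$. Fix a non-empty class, and put $\bar\Pi=2^{\sum_jk_j-\max_jk_j}$. Its elements satisfy $\bar\Pi\le\Pi(w)\le2^m\bar\Pi$.

By Claim 2, one of the products $\prod_jx_j$ and $\prod_jy_j$ is at most $C^{m+1}\bar\Pi^{11/20}$. Round the factors of that product up to powers of two. There are at most $\prod_j(k_j+2)$ possible outcomes. By Claim 3, the class has at most $C^{m+1}\bar\Pi^{11/4}\prod_j(k_j+2)$ elements. Its contribution to the sum is therefore at most
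$$C^{m+1}\,\bar\Pi^{-1/4}\prod_j(k_j+2).$$

We have $\log(\|a(n)\|\,\|a(n)^{-1}\|)\ge|n|/C$ and $a(n_j)=(g_j^-)^{-1}w\,u_j^{-1}$. Hence $R_j\le C(1+\sum_{l\ne j}R_l)$ for every $j$. This gives $\max_jR_j\le C(m+1)\Pi(w)$, and so $2^{\sum_jk_j}\le C^{m+1}\bar\Pi^2$. Summing over all classes, we get at most
$$C^{m+1}\Big(\sum_{k\ge0}(k+2)2^{-k/8}\Big)^{m+1},$$
which proves the proposition. \hfill$\blacksquare$

\subsection{The random walk}
Let $\mu_0$ be the probability measure on $\Z^5\cong a(\Z^5)$ with $\mu_0(0)=2/3$ and $\mu_0(\pm e_i)=1/30$. For $0<\varepsilon\le1/4$, put
$$\mu=(1-\varepsilon)\mu_0+\varepsilon\delta_t,\qquad z_0=1/\rho_\Gamma,\qquad q_n=z_0^n\,\mu^{*n}(\{1\}).$$
Since $\mu(\{1\})\ge1/2$, convolution by $\mu$ is a positive operator on $\ell^2(\Gamma)$, of norm $\rho_\Gamma$. Hence $q_n$ is non-increasing, and $\mu^{*n}(\{w\})\le\mu^{*n}(\{1\})$ for all $w$.

Let $\cG(w|z)=\sum_n\mu^{*n}(\{w\})z^n$. Let $\cF(w|z)$ be the generating function of the first passage time from $1$ to $w$, so that $\cG(w|z)=\cF(w|z)\,\cG(1|z)$. Denote by $\cG_0$ and $\cF_0$ the same functions for $\mu_0$. We use the classical estimates \cite{LL10}
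$$\mu_0^{*k}(0)\asymp k^{-5/2}\qquad\text{and}\qquad\cF_0(n|1)\le C(1+|n|)^{-3}.$$
The next lemma is an instance of the standard analysis of free products \cite{Ca88,Wo00}. We include the proof.

\begin{lemma}\label{green}
For all small $\varepsilon$, we have
$$\cF(a(n)|z_0)\le C(1+|n|)^{-3},\qquad\cF(t|z_0)\le C\varepsilon,\qquad\sum_nq_n<\infty,\qquad\sum_nn^2q_n=\infty.$$
\end{lemma}

{\it Proof.} Let $0<z<z_0$. Put $f=\cF(t|z)$ and $h=\varepsilon zf$. Then $h$ is the weight of an excursion that leaves a copy of $\Z^5$ through an edge labelled $t$ and comes back. Summing over such excursions gives
\begin{equation}\label{sub}
\cG(a(n)|z)=\frac{\cG_0(n|\zeta)}{1-h},\qquad\text{where }\ \zeta=\frac{(1-\varepsilon)z}{1-h}.
\end{equation}
The left side is finite, so $h<1$ and $\zeta\le1$. In particular $z\le2$. Moreover $\cF(a(n)|z)=\cF_0(n|\zeta)\le\cF_0(n|1)$.

Let $V(\zeta)=1-1/\cG_0(0|\zeta)$ be the first return generating function of $\mu_0$. Then $V(1)<1$ and $V'(1)<\infty$. Conditioning on the first step gives
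\begin{equation}\label{first}
f=\varepsilon z+(1-h)V(\zeta)f.
\end{equation}
Hence $f\le C\varepsilon$ and $h\le C\varepsilon^2$. Letting $z$ increase to $z_0$ proves the first three assertions.

By \eqref{first}, $h$ solves $\Psi(z,h)=0$, where
$$\Psi(z,h)=h-\varepsilon^2z^2-h(1-h)\,V\Big(\frac{(1-\varepsilon)z}{1-h}\Big).$$
Suppose that $\zeta(z_0)<1$. Then $\Psi$ is analytic near $(z_0,h(z_0))$. At that point $\partial_h\Psi\ge1-V(1)-hV'(1)$, which is positive for small $\varepsilon$. By the implicit function theorem and \eqref{sub}, the function $\cG(1|\cdot)$ extends analytically across $z_0$. This contradicts Pringsheim's theorem. So $\zeta(z_0)=1$.

All the series in \eqref{sub} have non-negative coefficients, and $\zeta'\ge1-\varepsilon$. Thus $\cG''(1|z)\ge(1-\varepsilon)^2\,\cG_0''(0|\zeta(z))$, which tends to infinity as $z\to z_0$. This is the last assertion. \hfill$\blacksquare$

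{\bf Proof of Theorem \ref{B}.} By Lemma \ref{green}, the sequence $n^4q_n$ is unbounded. So there is an infinite set $\mathcal N$ of integers $n$ such that $k^4q_k\le n^4q_n$ for all $1\le k\le n$. For $n\in\mathcal N$ and $M\ge1$, we then have
\begin{equation}\label{double}
q_{\lceil n/M\rceil}\le M^4q_n.
\end{equation}

Let $w\in\cW_m$. A path from $1$ to $w$ must visit $a(n_0)$, then $a(n_0)t$, then $a(n_0)\,t\,a(n_1)$, and so on. Therefore
$$\cG(w|z)=\cG(1|z)\;\cF(t|z)^m\prod_{j=0}^m\cF(a(n_j)|z).$$
This is a product of $M=2m+2$ power series. In each of them, the coefficient of $z^k$ is at most $\mu^{*k}(\{1\})$.

In every term that contributes to the coefficient of $z^n$, some factor has degree at least $n/M$. At $z=z_0$, bound that factor by $q_{\lceil n/M\rceil}$ and sum the other factors freely. For small $\varepsilon$, Lemma \ref{green} gives
$$z_0^n\,\mu^{*n}(\{w\})\le M\,q_{\lceil n/M\rceil}\;\cG(1|z_0)\;C^{m+1}(C\varepsilon)^{m-1}\,\Pi(w)^{-3}.$$
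By \eqref{double}, for all $n\in\mathcal N$ we obtain
$$\frac{\mu^{*n}(\{w\})}{\mu^{*n}(\{1\})}\le\Theta(w):=(2m+2)^5\;\cG(1|z_0)\;C^{m+1}(C\varepsilon)^{m-1}\,\Pi(w)^{-3}.$$

The constants $C$ do not depend on $\varepsilon$. By Proposition \ref{count}, we can therefore fix $\varepsilon$ so small that $\Theta$ is summable over $\Gamma\cap\Omega$. Pass to a sequence $n_k\in\mathcal N$ along which these ratios converge for every $w$. By dominated convergence they converge in $\ell^1(\Gamma\cap\Omega)$, and the limit equals $1$ at the identity. Normalizing proves the first assertion.

Finally, let $o\in X$ be the point fixed by the orthogonal group. The set $\Omega$ is the full preimage of a compact neighborhood of $o$. If \eqref{LLT} held with some normalization $c_n$, then $c_n\mu^{*n}(\Omega)$ would be bounded below for large $n$, while $c_n\mu^{*n}(\{1\})$ would tend to $0$. This is impossible along $(n_k)$. \hfill$\blacksquare$

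\end{document}
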